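\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amssymb,amsmath}
\usepackage[breaklinks]{hyperref}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\1}{\mathbf 1}
\newcommand{\cC}{\mathcal C}
\newcommand{\cI}{\mathcal I}
\newcommand{\sL}{\mathsf L}
\newcommand{\sR}{\mathsf R}
\newcommand{\n}{\{1,\ldots,n\}}
\newcommand{\eqdef}{\stackrel{\mathrm{def}}{=}}
\DeclareMathOperator{\Var}{Var}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{A Maurey--Pisier theorem for metric $X_p$ inequalities}
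\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix $2<q<\infty$. We prove that an arbitrary metric space either contains every finite subset of $L_q$ with distortion arbitrarily close to $1$, or satisfies a two-exponent version of the metric $X_p$ inequality of Naor and Schechtman that fails in $L_q$. Up to endpoints, the admissible exponents are determined by the set of those $s$ for which $L_s$ is finitely representable in the space. For Banach spaces this extends the Maurey--Pisier theorem to the exponents that lie between $2$ and the cotype. As consequences, we compute the growth exponent of the distortion of $\ell_q^n$ in every infinite dimensional Banach space, we obtain a power-type dichotomy for embeddings of $\ell_q$ grids into every metric space, and we find the best H\"older exponent with which the finite subsets of $L_q$ embed into any given Banach space of nontrivial type.
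\end{abstract}

\maketitle

\section{Introduction}

\subsection{Nontechnical overview}
Say that a metric space $A$ is \emph{finitely representable} in a metric space $M$ if every finite subset of $A$ embeds into $M$ with distortion arbitrarily close to $1$. The subject of this article is the set
$$
\sigma(M)\eqdef\big\{q\in[1,\infty):\ L_q\ \text{is finitely representable in}\ M\big\},
$$
which we call the spectrum of $M$. We shall show that whenever an exponent $q>2$ is missing from $\sigma(M)$, its absence is certified by an inequality from one explicit family. No assumption is made on $M$.

The model for such a statement is the theorem of Maurey and Pisier~\cite{MP76}, which builds on work of Krivine~\cite{Kri76}. Let $Y$ be an infinite dimensional Banach space, let $p_Y$ be the supremum of its Rademacher types and let $q_Y$ be the infimum of its cotypes. If $q_Y=\infty$ then $\sigma(Y)=[1,\infty)$, and otherwise
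\begin{equation}\label{eq:MP}
[p_Y,2]\cup\{q_Y\}\subseteq\sigma(Y)\subseteq[p_Y,q_Y].
\end{equation}
So, type and cotype account for every missing exponent outside the interval $(2,q_Y)$. For general metric spaces there are analogous theorems at the two extremes. Bourgain, Milman and Wolfson~\cite{BMW86} proved that a form of metric type is the only obstruction to the finite representability of $L_1$, and Mendel and Naor~\cite{MN08} proved that a form of metric cotype is the only obstruction for $L_\infty$.

Inside $(2,q_Y)$ type and cotype give no information. The first example is $\sigma(L_p)=\{2,p\}$ for $p>2$, a fact that goes back to Paley~\cite{Pal36}. Starting from an inequality of Johnson, Maurey, Schechtman and Tzafriri~\cite{JMST79}, Naor and Schechtman~\cite{NS16} found a metric invariant, the metric $X_p$ inequality, that explains this example. In~\cite[Section~1.7]{NS16} they proposed to study the metric spaces that satisfy their inequality, and they singled out the description of the Banach spaces that satisfy it as a challenge that should come first. We give a description of Maurey--Pisier type in both settings. Since a gap in the spectrum need not begin at $2$, we allow a second exponent.

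Below, $e_1,\ldots,e_n$ is the standard basis of $\R^n$, and $v_S=\sum_{j\in S}v_je_j$ for $v\in\R^n$ and $S\subseteq\n$. Unless stated otherwise, $\e\in\{-1,1\}^n$ and the $k$-element set $S\subseteq\n$ are independent and uniformly distributed.

\begin{definition}\label{def:X}
Fix $2\le r<p<\infty$. A metric space $(M,d_M)$ is an \emph{$X_{r,p}$ metric space} if there is $K\in[1,\infty)$ with the following property. For all integers $1\le k\le n$ there is $m\in\N$ such that every $f:\Z_{2m}^n\to M$ satisfies
\begin{multline}\label{eq:metric}
\E\big[d_M(f(x+m\e_S),f(x))^p\big]\\
\le (Km)^p\bigg(\frac kn\sum_{j=1}^n\E\big[d_M(f(x+e_j),f(x))^p\big]+\Big(\frac kn\Big)^{\frac pr}\E\big[d_M(f(x+\e),f(x))^p\big]\bigg),
\end{multline}
where $x\in\Z_{2m}^n$ is uniformly distributed and independent of $(\e,S)$. A Banach space $Y$ is an \emph{$X_{r,p}$ Banach space} if there is $K\in[1,\infty)$ such that for all $1\le k\le n$ and $y_1,\ldots,y_n\in Y$,
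\begin{equation}\label{eq:linear}
\E\Big\|\sum_{j\in S}\e_jy_j\Big\|^p\le K^p\bigg(\frac kn\sum_{j=1}^n\|y_j\|^p+\Big(\frac kn\Big)^{\frac pr}\E\Big\|\sum_{j=1}^n\e_jy_j\Big\|^p\bigg).
\end{equation}
\end{definition}

The $X_p$ spaces of~\cite{NS16} are the case $r=2$.

\subsection{Detailed statements and technical background}
For metric spaces $A$ and $M$, let $c_M(A)$ be the infimum of those $D$ for which there are $\phi:A\to M$ and $s>0$ with $sd_A(x,y)\le d_M(\phi(x),\phi(y))\le Dsd_A(x,y)$ for all $x,y\in A$. Write $[m]_q^n$ for the grid $\{0,\ldots,m\}^n$ with the $\ell_q$ metric. By approximation, $q\in\sigma(M)$ if and only if $c_M([m]_q^n)=1$ for all $m,n$. In particular, $\sigma(M)$ is closed.

Banach spaces are real. If $E$ is a finite dimensional normed space and $Y$ is a Banach space, then the supremum of $c_Y(F)$ over the finite sets $F\subseteq E$ equals the infimum of the distortions of the linear embeddings of $E$ into $Y$. This is the Heinrich--Mankiewicz form of Ribe's theorem; see~\cite[Section~1]{GNS12}. Hence $\sigma(Y)$ is the usual set of those $q$ for which $Y$ contains almost isometric linear copies of every $\ell_q^n$.

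\begin{theorem}[Main theorem]\label{thm:main}
For every metric space $M$ and every $2\le r<p<\infty$,
$$
\sigma(M)\cap[r,p]=\emptyset\quad\implies\quad M\ \text{is an}\ X_{r,p}\ \text{metric space}\quad\implies\quad\sigma(M)\cap(r,p)=\emptyset.
$$
Consequently, for every $q\in(2,\infty)$ exactly one of the following holds.
\begin{enumerate}
\item $L_q$ is finitely representable in $M$.
\item $M$ is an $X_{r,p}$ metric space for some $2<r<q<p<\infty$.
\end{enumerate}
\end{theorem}

To our knowledge, the linear counterpart of Theorem~\ref{thm:main} is new as well.

\begin{theorem}[Linear version]\label{thm:linear}
For every Banach space $Y$ and every $2\le r<p<\infty$,
$$
\sigma(Y)\cap[r,p]=\emptyset\quad\implies\quad Y\ \text{is an}\ X_{r,p}\ \text{Banach space}\quad\implies\quad\sigma(Y)\cap(r,p)=\emptyset.
$$
\end{theorem}

\begin{remark}
As in the Maurey--Pisier theorem, the spectrum does not decide the endpoints. Let $q_j\downarrow2$ and $n_j^{q_j-2}\to\infty$. The $\ell_2$ sum of the spaces $\ell_{q_j}^{n_j}$ has every cotype greater than $2$, so its spectrum misses $(2,\infty)$. By~\eqref{eq:optimize} below, it is not an $X_{2,p}$ Banach space for any $p>2$.
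\end{remark}

The passage between the linear and metric settings involves no loss in the exponents. For Banach spaces and $r=2$, the next theorem was proved in~\cite{NS16}, with an explicit value of $m$.

\begin{theorem}\label{thm:equiv}
Fix $2\le r<p<\infty$. A metric space $M$ is an $X_{r,p}$ metric space if and only if~\eqref{eq:linear} holds, with a single constant $K$, in all the finite dimensional normed spaces that are finitely representable in $M$.
\end{theorem}

\subsection{Quantitative nonembeddability}
For the target $L_p$, the sharp value of $m$ in the metric $X_p$ inequality was found by Naor~\cite{Nao16}, who deduced sharp bounds for grids and snowflakes of $L_q$. See~\cite{Are26,CHX26,ZY26} for recent refinements. The results below concern general targets. For $r<q<p$ denote
\begin{equation}\label{eq:gamma}
\gamma(r,q,p)\eqdef\frac{\big(\frac1r-\frac1q\big)\big(\frac1q-\frac1p\big)}{\frac1r-\frac1p}.
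\end{equation}

\subsubsection{The distortion of $\ell_q^n$}
The Maurey--Pisier theorem gives $c_Y(\ell_q^n)=n^{1/q-1/p_Y+o(1)}$ for $q\le p_Y$ and $c_Y(\ell_q^n)=n^{1/q_Y-1/q+o(1)}$ for $q\ge q_Y$. Also, $c_Y(\ell_q^n)=1$ for $q\in\sigma(Y)$. By~\eqref{eq:MP}, the following theorem covers all the remaining cases.

\begin{theorem}\label{thm:exponent}
Let $Y$ be a Banach space and let $2\le a<b<\infty$ satisfy $\sigma(Y)\cap[a,b]=\{a,b\}$. Then for every $q\in(a,b)$,
$$
\lim_{n\to\infty}\frac{\log c_Y(\ell_q^n)}{\log n}=\gamma(a,q,b).
$$
\end{theorem}

For $Y=L_p$ this is the exponent $(p-q)(q-2)/(q^2(p-2))$ of~\cite{FJS88}. The same exponent was obtained for the Schatten class $S_p$ in~\cite{NS16}. For general $Y$, Krivine's theorem shows that $c_Y(\ell_q^n)\to\infty$ when $q\notin\sigma(Y)$, and~\cite{AM85} contains a quantitative version of that theorem. We know of no earlier polynomial lower bound that holds for every $Y$ in the range $2<q<q_Y$.

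\subsubsection{Grids}
Matou\v sek~\cite{Mat92} proved that if $q\notin\sigma(M)$ then the finite subsets of $L_q$ do not embed into $M$ with bounded distortion. Power-type rates for $q=1$ and $q=\infty$ come from~\cite{BMW86,MN08}. We obtain such a rate for every $q\in(2,\infty)$, on grids whose side length is polynomial in the dimension.

\begin{theorem}[Dichotomy for grids]\label{thm:grids}
Let $M$ be a metric space and let $2<r<q<p<\infty$ satisfy $\sigma(M)\cap[r,p]=\emptyset$. There is $C\in[1,\infty)$ such that for all $m,n\in\N$,
\begin{equation}\label{eq:grids}
m\ge n^C\implies c_M\big([m]_q^n\big)\ge\frac1C\,n^{\gamma(r,q,p)}.
\end{equation}
Consequently, for every metric space $M$ and every $q\in(2,\infty)$, either $c_M(F)=1$ for all finite $F\subseteq L_q$, or there are $\alpha>0$ and arbitrarily large finite sets $F\subseteq L_q$ with $c_M(F)\ge(\log|F|)^\alpha$.
\end{theorem}

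Our proof uses compactness, and it gives no explicit value for $C$.

\begin{question}
Does~\eqref{eq:grids} hold under the assumption $m\ge Cn^{C_0}$, where $C_0$ does not depend on $M$?
\end{question}

\subsubsection{Snowflakes and coarse embeddings}
For $f:\ell_q\to Y$ and $t>0$ write
$$
\omega_f(t)\eqdef\inf_{\|x-y\|_q\ge t}\|f(x)-f(y)\|\qquad\text{and}\qquad\Omega_f(t)\eqdef\sup_{\|x-y\|_q\le t}\|f(x)-f(y)\|.
$$

\begin{theorem}\label{thm:holder}
Let $Y$ be a Banach space of nontrivial type, let $q\in(2,\infty)$, and denote $q^+=\inf(\sigma(Y)\cap[q,\infty))\in[q,\infty]$. For every $\theta>q/q^+$ there is $C<\infty$ such that every $f:\ell_q\to Y$ satisfies
\begin{equation}\label{eq:compression}
\forall\,t\ge1,\qquad\omega_f(t)\le C\,\Omega_f(1)\,t^\theta.
\end{equation}
If $q^+<\infty$, then $q/q^+$ is the largest $\theta\in(0,1]$ for which the finite subsets of $(L_q,\|x-y\|_q^\theta)$ embed into $Y$ with uniformly bounded distortion.
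\end{theorem}

For $Y=L_p$ and $2<q<p$, the last assertion was conjectured in~\cite{NS16} and proved in~\cite{Nao16}; we claim no novelty for that target. When $q^+=\infty$ there is no coarse embedding of $\ell_q$ into $Y$ at all~\cite{MN08}.

\subsection{Symmetric structures and the sources of the argument}
The proof of Theorem~\ref{thm:main} has three steps.

First we consider symmetric norms. If the growth exponent of $\|e_1+\ldots+e_k\|$ stays near $1/q$ for many scales, or passes through $1/q$ from above, then disjoint copies of the vector $(j^{-1/q})_j$ nearly span $\ell_q^d$. Such vectors are familiar from work around Krivine's theorem~\cite{Ros78,Pis83,AM85,Ast22}. We combine them with the blocking argument of James~\cite{Jam64}.

Next we split an arbitrary Rademacher sum into random blocks. The use of concentration to produce almost symmetric blocks goes back to Amir and Milman~\cite{AM80}. The point here is that the two quantities that can prevent concentration, the largest summand and the weak variance, are controlled by the two terms on the right-hand side of~\eqref{eq:linear}. This gives a recursion between three consecutive scales, from which~\eqref{eq:linear} follows by a maximum principle.

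Finally, we pass to metric spaces by a discrete form of metric differentiation, in the spirit of~\cite{Mat92,Kir94}. The iteration of an inequality of fixed dimension in the proof of Theorem~\ref{thm:grids} is a three-scale variant of the submultiplicativity arguments of~\cite{BMW86,MN08}. The combination of smoothing and $K$-convexity in the proof of Theorem~\ref{thm:holder} comes from~\cite{MN08}.

\section{Preliminaries}

Fix a nonempty metric space $M$. Let $\cC_n$ be the set of those seminorms $N$ on $\R^n$ for which the normed space $(\R^n/\ker N,N)$ is finitely representable in $M$. Thus $q\in\sigma(M)$ if and only if $\|\cdot\|_q\in\cC_n$ for all $n$. Let $\mathcal D_n$ be the set of pseudometrics on $\Z^n$ of the form $d(u,v)=s\,d_M(g(u),g(v))$, where $s>0$ and $g:\Z^n\to M$.

\begin{lemma}\label{lem:closed}
The classes $\cC_n$ have the following properties.
\begin{enumerate}
\item If $N\in\cC_n$ and $A:\R^d\to\R^n$ is linear, then $N\circ A\in\cC_d$.
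\item $\cC_n$ is closed under pointwise limits.
\item If $N$ is a seminorm on $\R^n$ and $(u,v)\mapsto N(u-v)$ is a pointwise limit on $\Z^n\times\Z^n$ of members of $\mathcal D_n$, then $N\in\cC_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
The quotient defined by $N\circ A$ is isometric to a subspace of the quotient defined by $N$, which gives (1). For (2) and (3), lift a finite subset of $\R^n/\ker N$ to points $u_1,\ldots,u_l\in\R^n$, so that $N(u_i-u_j)>0$ for $i\ne j$. In case (3), after an arbitrarily small perturbation and a dilation, we may assume that these points belong to $\Z^n$. In both cases the ratios of the approximating distances to the finitely many positive numbers $N(u_i-u_j)$ tend to $1$.
\end{proof}

Define $\pi:\Z_{2m}^n\to\{0,\ldots,m\}^n$ by letting $\pi(x)_j$ be the distance from $x_j$ to $0$ in the cycle $\Z_{2m}$.

\begin{lemma}\label{lem:fold}
We have $\pi(x+e_j)-\pi(x)=\pm e_j$ for all $x$ and $j$. If $x\in\Z_{2m}^n$ is uniformly distributed, then $\pi(x+\e)-\pi(x)$ is uniformly distributed on $\{-1,1\}^n$. Moreover, for every seminorm $N$ on $\R^n$ and every $p\ge1$,
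$$
\E\big[N(\pi(x+m\e_S)-\pi(x))^p\big]\ge\Big(\frac m2\Big)^p\,\E\big[N(\e_S)^p\big].
$$
\end{lemma}

\begin{proof}
The first assertion is clear. Since $\pi(x+me_j)_j=m-\pi(x)_j$, for each fixed $v\in\Z^n$ the coordinates of $\pi(x+v)-\pi(x)$ are independent and symmetric. This gives the second assertion. For $j\in S$, the $j$th coordinate of $\pi(x+m\e_S)-\pi(x)$ is $m-2\pi(x)_j$. Its mean absolute value is the trapezoidal approximation of $\frac1m\int_0^m|m-2t|\,dt=m/2$, so by convexity it is at least $m/2$. Now condition on $S$ and on the signs of the coordinates, and apply Jensen's inequality.
\end{proof}

We shall use the following computation several times. Let $r<q<p$ and $\kappa=(\frac1r-\frac1q)/(\frac1r-\frac1p)\in(0,1)$. Given an integer $\ell\ge2$, let $k$ be the largest power of $\ell$ that does not exceed $n^\kappa$. Then $(k/n)^{1/r}n^{1/q}\le k^{1/p}$, and therefore
\begin{equation}\label{eq:optimize}
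\frac{k^{1/q}}{k^{1/p}+(k/n)^{1/r}n^{1/q}}\ge\frac12k^{\frac1q-\frac1p}\ge\frac{n^{\gamma(r,q,p)}}{2\ell}.
\end{equation}

Given $2\le r<p<\infty$, $1\le k\le n$ and $\varphi:\Z^n\to[0,\infty)$, write
$$
\sL(\varphi)\eqdef\E\big[\varphi(\e_S)^p\big]\qquad\text{and}\qquad\sR(\varphi)\eqdef\frac kn\sum_{j=1}^n\varphi(e_j)^p+\Big(\frac kn\Big)^{\frac pr}\E\big[\varphi(\e)^p\big].
$$
For a finite abelian group $H$, a mapping $f:H\to M$ and $g\in H$, write
$$
\rho_{f,p}(g)\eqdef\bigg(\frac1{|H|}\sum_{x\in H}d_M(f(x+g),f(x))^p\bigg)^{\frac1p}.
$$
The function $\rho_{f,p}$ is even and subadditive. The next two propositions are the core of the article. They are proved in Sections~\ref{sec:linear} and~\ref{sec:transfer}.

\begin{proposition}\label{prop:linear}
If $2\le r<p<\infty$ and $\sigma(M)\cap[r,p]=\emptyset$, then there is $K\ge1$ such that $\sL(N)\le K^p\sR(N)$ for all $1\le k\le n$ and all $N\in\cC_n$.
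\end{proposition}

\begin{proposition}\label{prop:transfer}
Fix $2\le r<p<\infty$, $1\le k\le n$ and $K\ge1$, and suppose that $\sL(N)\le K^p\sR(N)$ for all $N\in\cC_n$. There is $m_0\in\N$ with the following property. For every integer $m\ge m_0$, every finite abelian group $H$, all $g_1,\ldots,g_n\in H$ and every $f:H\to M$, the function $\varphi(v)=\rho_{f,p}(\sum_jv_jg_j)$ satisfies
$$
\E\big[\varphi(m\e_S)^p\big]\le(2Km)^p\,\sR(\varphi).
$$
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:equiv}]
The linear condition in the theorem says that $\sL\le K^p\sR$ on $\cC_n$ for all $k\le n$. It implies~\eqref{eq:metric} with constant $2K$, by Proposition~\ref{prop:transfer} with $H=\Z_{2m}^n$ and $g_j=e_j$. Conversely, \eqref{eq:metric} involves finitely many points, so it passes from $M$ to $(\R^n,N)$ for every $N\in\cC_n$. Applying it to $f=\pi$ and using Lemma~\ref{lem:fold}, we get $\sL(N)\le(2K)^p\sR(N)$.
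\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:linear}]
By~\eqref{eq:optimize}, if $r<q<p$ then the standard bases of the spaces $\ell_q^n$ do not satisfy~\eqref{eq:linear} with a single constant. This gives the second implication of Theorem~\ref{thm:linear} and, through Theorem~\ref{thm:equiv}, that of Theorem~\ref{thm:main}. The first implication of Theorem~\ref{thm:main} follows from Proposition~\ref{prop:linear} and Theorem~\ref{thm:equiv}. That of Theorem~\ref{thm:linear} is Proposition~\ref{prop:linear} for $M=Y$ and $N(v)=\|\sum_jv_jy_j\|$. The final alternative in Theorem~\ref{thm:main} follows because $\sigma(M)$ is closed.
\end{proof}

\section{Nonembeddability}

In this section we deduce Theorems~\ref{thm:exponent}, \ref{thm:grids} and~\ref{thm:holder} from Propositions~\ref{prop:linear} and~\ref{prop:transfer}.

\begin{proof}[Proof of Theorem~\ref{thm:exponent}]
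Take $a<r<q<p<b$. By Theorem~\ref{thm:linear}, $Y$ satisfies~\eqref{eq:linear} with some constant $K$. Apply this to the image of the standard basis under a linear embedding of $\ell_q^n$. By~\eqref{eq:optimize} with $\ell=2$ we get $c_Y(\ell_q^n)\ge n^{\gamma(r,q,p)}/(4K)$. The lower bound follows by letting $r\downarrow a$ and $p\uparrow b$.

For the upper bound, choose $E\subseteq Y$ that is $2$-isomorphic to $\ell_a^n$. Choose finitely many norm-one functionals on $Y$ that norm $E$ up to a factor of $2$. Their common kernel $Y_0$ has finite codimension $d$, and $\|x\|\le2\|x+y\|$ for all $x\in E$ and $y\in Y_0$. Take a $2$-isomorphic copy of $\ell_b^{n(d+1)}$ in $Y$ and split its basis into $n$ groups of size $d+1$. The span of each group contains a nonzero vector of $Y_0$, so $Y_0$ contains a $2$-isomorphic copy of $\ell_b^n$. It follows that $\R^n$ with the norm
$$
N(x)=\max\big\{n^{\frac1q-\frac1a}\|x\|_a,\|x\|_b\big\}
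$$
embeds into $Y$ with distortion bounded by a universal constant. Put $\vartheta=(\frac1q-\frac1b)/(\frac1a-\frac1b)$. By H\"older's inequality,
\[
N(x)\le\|x\|_q\le\|x\|_a^\vartheta\|x\|_b^{1-\vartheta}\le n^{\gamma(a,q,b)}N(x).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:grids}]
Since $\sigma(M)$ is closed, there are $2<r'<r$ and $p'>p$ with $\sigma(M)\cap[r',p']=\emptyset$. Let $K$ be given by Proposition~\ref{prop:linear} for $(r',p')$, and fix an integer $\ell\ge2$ so large that
$$
2K\ell^{1/p'}\le\tfrac14\ell^{1/p}\qquad\text{and}\qquad2K\ell^{-1/r'}\le\tfrac14\ell^{-1/r}.
$$
Let $T\ge2$ be an integer that is at least the value of $m_0$ in Proposition~\ref{prop:transfer}, for the exponents $(r',p')$, dimension $\ell^2$ and subsets of size $\ell$.

Because $c_M([m]_q^n)$ is nondecreasing in $n$, we may assume that $n\ge\ell$ is a power of $\ell$. After rescaling $d_M$, suppose that $\phi:[m]_q^n\to M$ satisfies $\|x-y\|_q\le d_M(\phi(x),\phi(y))\le D\|x-y\|_q$. Put $f=\phi\circ\pi$, and for $t\in\N$ and $k\le n$ define
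$$
\Gamma(t,k)\eqdef\frac1t\Big(\E\big[\rho_{f,p'}(t\e_S)^{p'}\big]\Big)^{\frac1{p'}},\qquad\text{where }|S|=k.
$$
By subadditivity and Lemma~\ref{lem:fold},
\begin{equation}\label{eq:Gamma bounds}
\Gamma(t,k)\le\Gamma(1,k)\le Dk^{1/q}\qquad\text{and}\qquad\Gamma(m,k)\ge\tfrac12k^{1/q}.
\end{equation}

Let $k$ be a power of $\ell$ with $1<k<n$. Choose disjoint sets $S_1,\ldots,S_{\ell^2}\subseteq\n$ of size $k/\ell$ and $\delta\in\{-1,1\}^n$ uniformly at random. Apply Proposition~\ref{prop:transfer}, with $T$ in the role of $m$, to the elements $g_i=t\delta_{S_i}$ of $\Z_{2m}^n$, and average. The result is
\begin{equation}\label{eq:Gamma recursion}
\Gamma(Tt,k)\le\frac14\Big(\ell^{1/p}\,\Gamma(t,k/\ell)+\ell^{-1/r}\,\Gamma(t,\ell k)\Big).
\end{equation}

Denote $B(k)=D(k^{1/p}+(k/n)^{1/r}n^{1/q})$. Since $r<p$, both $\ell^{1/p}B(k/\ell)$ and $\ell^{-1/r}B(\ell k)$ are at most $B(k)$. Let $Q_i$ be the maximum of $\Gamma(T^i,k)/B(k)$ over $k\in\{1,\ell,\ell^2,\ldots,n\}$. By~\eqref{eq:Gamma bounds}, this ratio is at most $1$ when $k\in\{1,n\}$, and $Q_0\le n$. Hence~\eqref{eq:Gamma recursion} gives $Q_{i+1}\le\max\{1,Q_i/2\}$, so $Q_i\le1$ for $i=\lceil\log_2n\rceil$.

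For this $i$, the number $nT^i$ is at most a fixed power of $n$. If $m\ge nT^i$, then by dividing $m$ by $T^i$ with remainder and using subadditivity we obtain
$$
\tfrac12k^{1/q}\le\Gamma(m,k)\le\Gamma(T^i,k)+\frac{T^i}m\Gamma(1,k)\le2B(k)
$$
for all $k\in\{1,\ell,\ldots,n\}$. By~\eqref{eq:optimize}, $D\ge n^{\gamma(r,q,p)}/(8\ell)$. This proves~\eqref{eq:grids}. The last assertion follows by taking $F=[\lceil n^C\rceil]_q^n$, for which $\log|F|\le n^2$ when $n$ is large.
\end{proof}

For Theorem~\ref{thm:holder} we need Pisier's $K$-convexity theorem~\cite{Pis82} in its Gaussian form; see also~\cite{Mau03}. If $Y$ has nontrivial type and $1<p<\infty$, then there is $K'<\infty$ such that for every $d$ and every bounded strongly measurable $\psi:\R^d\to Y$,
\begin{equation}\label{eq:Kconvex}
\E\Big\|\sum_{i=1}^dG_i\,\E\big[G_i'\psi(G')\big]\Big\|^p\le(K')^p\,\E\|\psi(G)\|^p.
\end{equation}
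Here and below $G,G'$ are independent standard Gaussian vectors in $\R^d$.

\begin{proposition}\label{prop:coarse}
Let $2\le r<q<p<\infty$ and let $Y$ be an $X_{r,p}$ Banach space of nontrivial type. Then~\eqref{eq:compression} holds with $\theta=q/p$.
\end{proposition}

\begin{proof}
The constants $C_1,C_2,\ldots$ depend only on $Y,r,q,p$. We may assume that $\Omega_f(1)=1$, so that $\|f(x)-f(y)\|\le\|x-y\|_q+1$. Let $d\in\N$ be specified later, and put $\mathbb T=\R/2\pi\Z$, where in this formula $\pi$ is the usual constant. Define $\iota:\mathbb T^d\to\ell_q^{2d}$ by $\iota(x)=(\cos x_i,\sin x_i)_{i=1}^d$. Choose a Borel mapping $\tilde\iota:\mathbb T^d\to\ell_q^{2d}$ with finite range such that $\|\tilde\iota-\iota\|_q\le1$ pointwise, and set $F=f\circ\tilde\iota$.

With $x\in\mathbb T^d$ uniformly distributed, define for $U\subseteq\{1,\ldots,d\}$, $k\le d$ and $t>0$,
$$
\cI_U(t)\eqdef\big(\E\|F(x+tG_U)-F(x)\|^p\big)^{\frac1p}\qquad\text{and}\qquad\cI(t,k)\eqdef\bigg(\binom dk^{-1}\sum_{|U|=k}\cI_U(t)^p\bigg)^{\frac1p}.
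$$
Since $\|F(x+v)-F(x)\|\le\|v\|_q+3$ and $\E\|G_U\|_q^p\le|U|^{p/q}\,\E|G_1|^p$, we have
\begin{equation}\label{eq:I upper}
\cI(t,k)\le C_1\big(tk^{1/q}+1\big).
\end{equation}
We claim that if $k\le n\le d$ and $j$ divides both $k$ and $n$, then for all $t,u>0$,
\begin{equation}\label{eq:I key}
\cI(t,k)\le2\,\cI(u,n)+C_2\frac tu\bigg(\Big(\frac kj\Big)^{\frac1p}\cI(u,j)+\Big(\frac kn\Big)^{\frac1r}\cI(u,n)\bigg).
\end{equation}

To prove~\eqref{eq:I key}, fix disjoint sets $B_1,\ldots,B_{n/j}\subseteq\{1,\ldots,d\}$ of size $j$, and let $V$ be their union. The function $g(x)=\E F(x+uG'_V)$ is smooth in the coordinates that belong to $V$, and $\E\|F(x)-g(x)\|^p\le\cI_V(u)^p$. For $U\subseteq V$ denote
$$
\mathcal J_U\eqdef\Big(\E\Big\|\sum_{i\in U}G_i\partial_ig(x)\Big\|^p\Big)^{\frac1p}.
$$
If $i\in U$ then $\partial_ig(x)=u^{-1}\E[G_i'\psi_x(G')]$, where
$$
\psi_x(z)=\E\big[F(x+uz_U+uG_{V\setminus U})-F(x+uG_{V\setminus U})\big].
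$$
The function $\psi_x$ depends only on the coordinates in $U$. So~\eqref{eq:Kconvex}, Jensen's inequality and translation invariance give $\mathcal J_U\le K'\cI_U(u)/u$. Also, by integrating the derivative of $g$ along the segment from $x$ to $x+tG_U$, we get
$$
\cI_U(t)\le2\,\cI_V(u)+t\mathcal J_U.
$$
Now let $U$ be the union of $k/j$ of the sets $B_l$, chosen uniformly at random. Apply~\eqref{eq:linear} to the $n/j$ vectors $y_l=\sum_{i\in B_l}G_i\partial_ig(x)$ and average over $x$ and $G$. The signs are absorbed by the symmetry of $G$, so
$$
\E_U\big[\mathcal J_U^p\big]\le K^p\bigg(\frac kn\sum_{l=1}^{n/j}\mathcal J_{B_l}^p+\Big(\frac kn\Big)^{\frac pr}\mathcal J_V^p\bigg).
$$
Combine these three estimates and take the $L_p$ norm over a uniformly random choice of the sets $B_l$. This proves~\eqref{eq:I key} with $C_2=KK'$.

We now iterate~\eqref{eq:I key}. Since $q>r$, we can fix a power of two $L$ such that $\zeta\eqdef L^{1-q/r}$ satisfies $(2+C_2)\zeta^{1/p}\le1/2$. Let $k$ be a power of two, and put
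$$
t_i=L^{-i/r},\qquad k_i=L^ik,\qquad w_i=t_i^qk_i=\zeta^ik,\qquad b_i=w_i^{-1/p}\,\cI(t_i,k_i).
$$
Let $I\ge0$ be the first index with $w_I<L^{q/r}$, and take $d=k_I$. Then $1\le w_I<L^{q/r}$, so $b_I\le C_3$ by~\eqref{eq:I upper}.

For $i<I$ we have $t_{i+1}^qk_i\ge1$. Hence there is a power of two $j\le k_i$ with $1\le t_{i+1}^qj<2$. It satisfies $k_i/j\le w_i$ and $\cI(t_{i+1},j)\le3C_1$. Use~\eqref{eq:I key} with $(t,u,k,n)$ replaced by $(t_i,t_{i+1},k_i,k_{i+1})$. Since $(t_i/t_{i+1})(k_i/k_{i+1})^{1/r}=1$, we obtain
$$
b_i\le(2+C_2)\zeta^{1/p}b_{i+1}+3C_1C_2L^{1/r}\le\tfrac12b_{i+1}+C_4.
$$
Thus $b_0\le C_5$, that is, $\cI(1,k)\le C_5k^{1/p}$.

Let $c>0$ be the median of $|\sin(G_1/2)|$. We have $\|\iota(x+G_U)-\iota(x)\|_q^q\ge\sum_{i\in U}|\sin(G_i/2)|^q$. So if $|U|=k$, then with probability at least $1/2$,
$$
\|\tilde\iota(x+G_U)-\tilde\iota(x)\|_q\ge c(k/2)^{1/q}-2.
$$
Given $t\ge1$, let $k$ be the least power of two for which the right-hand side is at least $t$. Then $k\le C_6t^q$, and $\omega_f(t)\le2\,\cI(1,k)\le C_7t^{q/p}$.
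\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:holder}]
If $q^+=q$ then~\eqref{eq:compression} follows from $\omega_f(t)\le\lceil t\rceil\Omega_f(1)$. Otherwise choose $2<r<q<p<q^+$ with $\sigma(Y)\cap[r,p]=\emptyset$ and $q/p\le\theta$, and apply Theorem~\ref{thm:linear} and Proposition~\ref{prop:coarse}.

Suppose that the finite subsets of $(L_q,\|x-y\|_q^\theta)$ embed into $Y$ with uniformly bounded distortion. Then $(\ell_q,\|x-y\|_q^\theta)$ admits a bi-Lipschitz embedding into an ultrapower of $Y$. The ultrapower has nontrivial type and the same spectrum as $Y$, so~\eqref{eq:compression} forces $\theta\le q/q^+$. Conversely, if $q^+<\infty$ then $(L_q,\|x-y\|_q^{q/q^+})$ is isometric to a subset of $L_{q^+}$ by~\cite[Remark~5.10]{MN04}, and $q^+\in\sigma(Y)$.
\end{proof}

\section{Proof of Proposition~\ref{prop:linear}}\label{sec:linear}

Throughout this section $2\le r<p<\infty$ and $\sigma(M)\cap[r,p]=\emptyset$. The only facts about the classes $\cC_n$ that we use are this assumption and parts (1) and (2) of Lemma~\ref{lem:closed}.

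\subsection{Symmetric seminorms}
Call a seminorm $N$ on $\R^n$ \emph{symmetric} if it is invariant under permutations of the coordinates and changes of their signs. In that case $N(x)\le N(y)$ whenever $|x_j|\le|y_j|$ for all $j$. The function
$$
\lambda(k)=\lambda_N(k)\eqdef N(e_1+\ldots+e_k)
$$
is nondecreasing and subadditive, and it is positive unless $N=0$. Vectors with fewer than $n$ coordinates are padded with zeros, and $x\otimes y$ is the vector with coordinates $x_iy_j$, listed in any fixed order. The goal of this subsection is the following lemma.

\begin{lemma}\label{lem:symmetric}
There is an integer $\ell\ge2$ such that every symmetric $N\in\cC_{\ell^2}$ satisfies
$$
\lambda(\ell)\le\frac18\Big(\ell^{1/p}\lambda(1)+\ell^{-1/r}\lambda(\ell^2)\Big).
$$
\end{lemma}

Its proof uses three auxiliary statements. The first is James's blocking argument.

\begin{lemma}\label{lem:james}
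For every $B\ge1$ there is $h\in\N$ such that if $N\in\cC_n$ is symmetric and $y_1,\ldots,y_h\in\R^n$ have disjoint supports, then $N(y_1+\ldots+y_h)\ge B\min_iN(y_i)$.
\end{lemma}

\begin{proof}
Every finite dimensional norm is a pointwise limit of seminorms of the form $\|Ax\|_\infty$. Since $p\notin\sigma(M)$, Lemma~\ref{lem:closed} therefore yields $d\in\N$ and $\eta>0$ such that no member of $\cC_d$ lies between $\|\cdot\|_\infty$ and $(1+\eta)\|\cdot\|_\infty$. If $y_1,\ldots,y_d$ have disjoint supports and $\min_iN(y_i)>0$, then for all $a\in\R^d$,
$$
\|a\|_\infty\le N\Big(\sum_{i=1}^d\frac{a_iy_i}{N(y_i)}\Big)\le\frac{N(y_1+\ldots+y_d)}{\min_iN(y_i)}\|a\|_\infty.
$$
So the assertion holds with $h=d$ and $B=1+\eta$. By grouping the vectors and using induction, it holds with $h=d^s$ and $B=(1+\eta)^s$ for every $s\in\N$.
\end{proof}

\begin{lemma}\label{lem:power}
Fix $q\in[r,p]$ and denote $w^n=(j^{-1/q})_{j=1}^n$. There is $C\ge1$ such that for every $n$ and every symmetric $N\in\cC_n$,
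$$
N(w^n)\le C\big(\lambda(1)+n^{-1/q}\lambda(n)\big).
$$
\end{lemma}

\begin{proof}
Since $q\notin\sigma(M)$, there are $d\in\N$ and $\eta\in(0,1)$ such that no member of $\cC_d$ lies between $(1-\eta)\|\cdot\|_q$ and $\|\cdot\|_q$. We show that $C=d/\eta$ works. This is clear if $n<d$ or $N=0$. Otherwise put $n'=\lfloor n/d\rfloor$ and $E=d(\lambda(1)+n^{-1/q}\lambda(n))$.

Take $a\in\R^d$ with $\|a\|_q=1$, and let $z_1\ge z_2\ge\ldots$ be the absolute values of the coordinates of $a\otimes w^{n'}$. For $t>0$,
$$
|\{j:\ z_j\ge t\}|=\sum_{i=1}^d\min\big\{n',\lfloor|a_i|^qt^{-q}\rfloor\big\}.
$$
This is at most $t^{-q}$, so $z_j\le j^{-1/q}$ for all $j$. If $t=j^{-1/q}$ with $d<j\le n'$, then it is at least $j-d$, so $z_{j-d}\ge j^{-1/q}$. The first $d$ coordinates of $w^n$ contribute at most $d\lambda(1)$ to $N(w^n)$, and the coordinates beyond $n'$ contribute at most $(n/d)^{-1/q}\lambda(n)$. Therefore
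$$
N(w^n)-E\le N(a\otimes w^{n'})\le N(w^n).
$$
The seminorm $a\mapsto N(a\otimes w^{n'})/N(w^n)$ belongs to $\cC_d$, so the choice of $\eta$ forces $E\ge\eta N(w^n)$.
\end{proof}

\begin{lemma}\label{lem:three}
Fix $q\in[r,p]$. There is $h\in\N$ such that for every symmetric $N\in\cC_n$, the numbers $a_j=2^{-j/q}\lambda(2^j)$ satisfy
$$
h\le j\le\log_2n-h\implies a_j\le\tfrac12\max\{a_{j-h},a_{j+h}\}.
$$
\end{lemma}

\begin{proof}
Take integers $0\le\alpha<\beta\le\log_2n$. Define a symmetric seminorm on $\R^{2^{\beta-\alpha}}$ by
$$
N'(x)=2^{-\alpha/q}N\big(x\otimes(e_1+\ldots+e_{2^\alpha})\big),
$$
and put $w=w^{2^{\beta-\alpha}}$. Lemma~\ref{lem:power} gives $N'(w)\le2C\max\{a_\alpha,a_\beta\}$. For $\alpha<i\le\beta$, let $y_i$ be the restriction of $w$ to the coordinates in $(2^{i-\alpha-1},2^{i-\alpha}]$. These vectors have disjoint supports, and $N'(y_i)\ge2^{-i/q}\lambda(2^{i-1})\ge a_i/2$. In particular,
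\begin{equation}\label{eq:no peak}
\alpha\le i\le\beta\implies a_i\le4C\max\{a_\alpha,a_\beta\}.
\end{equation}
Let $h$ be given by Lemma~\ref{lem:james} for $B=32C^2$. Then among any $h$ indices in $(\alpha,\beta]$ there is one for which $a_i\le\max\{a_\alpha,a_\beta\}/(8C)$. Use this with $\alpha=j-h$ and $\beta=j+h$ to find two such indices, $\alpha'\in(j-h,j]$ and $\beta'\in(j,j+h]$. The lemma follows from~\eqref{eq:no peak} for $\alpha'\le j\le\beta'$.
\end{proof}

The next argument is where we use that the whole interval $[r,p]$ misses the spectrum.

\begin{proof}[Proof of Lemma~\ref{lem:symmetric}]
Suppose that for every $J\in\N$ the assertion fails for $\ell=2^J$ and some symmetric $N_J\in\cC_{\ell^2}$. Then $N_J\ne0$. Define $\Phi_J:[0,2]\to\R$ by
$$
\Phi_J(j/J)=\frac1J\log_2\frac{\lambda_{N_J}(2^j)}{\lambda_{N_J}(1)}\qquad(j=0,\ldots,2J)
$$
and by affine interpolation. These functions are $1$-Lipschitz and vanish at $0$, so a subsequence converges uniformly to some $\Phi$. The failure of the assertion implies that
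\begin{equation}\label{eq:Phi}
\Phi(1)\ge\Phi(0)+\frac1p\qquad\text{and}\qquad\Phi(1)\ge\Phi(2)-\frac1r.
\end{equation}

Fix $s\in[1/p,1/r]$ and put $\Psi_s(t)=\Phi(t)-st$. Let $h$ and $a_j$ be as in Lemma~\ref{lem:three}, for $q=1/s$ and $N=N_J$. The positive numbers $b_i=a_{ih}$, where $0\le i\le2J/h$, satisfy $b_i\le\frac12\max\{b_{i-1},b_{i+1}\}$ at every interior index. Let $b_{i_0}$ be the smallest of them. By induction on $|i-i_0|$, we have $b_{i+1}\ge2b_i$ at the interior indices $i>i_0$, and $b_{i-1}\ge2b_i$ at the interior indices $i<i_0$.

Pass to a further subsequence along which $i_0h/J$ tends to some $t_s\in[0,2]$. Since
$$
\frac1J\log_2\frac{b_i}{b_0}=\Phi_J\Big(\frac{ih}J\Big)-s\frac{ih}J,
$$
all the difference quotients of $\Psi_s$ are at most $-1/h$ on $[0,t_s]$ and at least $1/h$ on $[t_s,2]$. Thus $t_s$ is the unique minimizer of $\Psi_s$, and also of $\Psi_{s'}$ whenever $|s'-s|<1/h$.

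It follows that $s\mapsto t_s$ is locally constant on $[1/p,1/r]$, hence equal to a constant $t_*$. If $t_*\ge1$ then $\Psi_{1/p}(1)<\Psi_{1/p}(0)$. If $t_*\le1$ then $\Psi_{1/r}(1)<\Psi_{1/r}(2)$. Either conclusion contradicts~\eqref{eq:Phi}.
\end{proof}

\subsection{Random blocks}
The following variance estimate is standard; see~\cite[Chapter~11]{BLM13}. We include its short derivation.

\begin{lemma}\label{lem:variance}
Let $N$ be a seminorm on $\R^n$, and let $\mathcal B$ be the set of linear functionals $\phi$ with $|\phi|\le N$. Let $\xi_1,\ldots,\xi_n$ be independent symmetric random vectors that take finitely many values, and put $Z=N(\sum_j\xi_j)$. Then
$$
\Var Z\le4\sup_{\phi\in\mathcal B}\sum_{j=1}^n\E\big[\phi(\xi_j)^2\big]+32\,\E\Big[Z\max_jN(\xi_j)\Big].
$$
\end{lemma}

\begin{proof}
Let $Z_j$ be obtained from $Z$ by replacing $\xi_j$ with an independent copy $\xi_j'$. If $\phi\in\mathcal B$ satisfies $\phi(\sum_j\xi_j)=Z$, then $Z-Z_j\le\phi(\xi_j-\xi_j')$ for all $j$. By the Efron--Stein inequality and symmetrization,
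$$
\Var Z\le\sum_j\E(Z-Z_j)_+^2\le4\,\E\sup_{\phi\in\mathcal B}\sum_j\phi(\xi_j)^2\le4\sup_{\phi\in\mathcal B}\sum_j\E\phi(\xi_j)^2+8\,\E\sup_{\phi\in\mathcal B}\Big|\sum_j\delta_j\phi(\xi_j)^2\Big|,
$$
where the $\delta_j$ are independent random signs. Condition on the $\xi_j$ and put $b=\max_jN(\xi_j)$. The function $t\mapsto t^2$ is $2b$-Lipschitz on $[-b,b]$. So, by the contraction inequality~\cite[Theorem~4.12]{LT91}, the conditional expectation of the last supremum is at most $4b\,\E_\delta N(\sum_j\delta_j\xi_j)$. The symmetry of the $\xi_j$ concludes the proof.
\end{proof}

Let $U_1,\ldots,U_n$ be uniformly distributed on $(0,1]$, independent of each other and of $\e$. For $N\in\cC_n$ and $t\in[0,1]$ define
$$
W(t)\eqdef\sum_{j=1}^n\e_j\1_{\{U_j\le t\}}e_j,\qquad\Lambda(t)\eqdef\E N(W(t)),\qquad R(t)\eqdef t^{1/p}\mu+t^{1/r}\nu,
$$
where $\mu=(\sum_jN(e_j)^p)^{1/p}$ and $\nu=(\E N(\e)^p)^{1/p}$.

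\begin{lemma}\label{lem:recursion}
Let $\ell$ be as in Lemma~\ref{lem:symmetric}. There is $C<\infty$ such that for every $n$, every $N\in\cC_n$ and every $t\in(0,\ell^{-2}]$,
$$
\Lambda(\ell t)\le\frac14\Big(\ell^{1/p}\Lambda(t)+\ell^{-1/r}\Lambda(\ell^2t)\Big)+CR(t).
$$
\end{lemma}

\begin{proof}
Define a random linear mapping $A:\R^{\ell^2}\to\R^n$ by $Ae_i=W(it)-W((i-1)t)$. Every realization of $N\circ A$ belongs to $\cC_{\ell^2}$. For $a\in\R^{\ell^2}$ we have $Aa=\sum_j\xi_j$, where the vectors
$$
\xi_j=\e_j\Big(\sum_{i=1}^{\ell^2}a_i\1_{\{(i-1)t<U_j\le it\}}\Big)e_j
$$
are independent and symmetric. Their laws do not change if the coordinates of $a$ are permuted or have their signs changed. So the seminorm $\overline N(a)=\E N(Aa)$ is symmetric, and $\lambda_{\overline N}(i)=\Lambda(it)$.

Because $p>r\ge2$, for $\phi\in\mathcal B$ we have
$$
\sum_j\E\phi(\xi_j)^2=t\|a\|_2^2\,\E\phi(\e)^2\le t\|a\|_2^2\nu^2\le\|a\|_2^2R(t)^2,
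$$
and also
$$
\Big(\E\max_jN(\xi_j)^2\Big)^{\frac12}\le\Big(\sum_j\E N(\xi_j)^p\Big)^{\frac1p}=\|a\|_p\,t^{1/p}\mu\le\|a\|_2R(t).
$$
Let $v(a)$ be the standard deviation of $N(Aa)$. Lemma~\ref{lem:variance} and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:deviation}
v(a)^2\le4\|a\|_2^2R(t)^2+32\|a\|_2R(t)\big(\overline N(a)+v(a)\big).
\end{equation}

Suppose that the lemma is false, and take a sequence of triples $(n,N,t)$ that violate it with $C\to\infty$. For each of them $0<\Lambda(\ell t)\le\ell\Lambda(t)$, so we may normalize $N$ to have $\Lambda(t)=1$. Then $R(t)\le\ell/C\to0$ and $\overline N\le\|\cdot\|_1$. Along a subsequence, $\overline N$ converges pointwise to a symmetric seminorm $N_\infty$ on $\R^{\ell^2}$, which satisfies
\begin{equation}\label{eq:limit violates}
\lambda_{N_\infty}(1)=1\qquad\text{and}\qquad\lambda_{N_\infty}(\ell)\ge\frac14\Big(\ell^{1/p}\lambda_{N_\infty}(1)+\ell^{-1/r}\lambda_{N_\infty}(\ell^2)\Big).
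\end{equation}
By~\eqref{eq:deviation}, $N(Aa)\to N_\infty(a)$ in probability for every $a$. Hence, on any finite set of vectors, $N_\infty$ can be approximated arbitrarily well by realizations of the seminorms $N\circ A$. We thus obtain a sequence in $\cC_{\ell^2}$ that converges to $N_\infty$ on all rational vectors. It is equicontinuous because it is bounded on the basis vectors, so it converges everywhere. Therefore $N_\infty\in\cC_{\ell^2}$, and~\eqref{eq:limit violates} contradicts Lemma~\ref{lem:symmetric}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:linear}]
Take $0\ne N\in\cC_n$ and put $Q=\sup_{0<t\le1}\Lambda(t)/R(t)$. This is finite, because $\Lambda(t)\le t\sum_jN(e_j)\le nR(t)$. If $t>1/\ell$, then Jensen's inequality gives $\Lambda(t)\le\Lambda(1)\le\nu\le\ell R(t)$. If $t\le1/\ell$, then Lemma~\ref{lem:recursion} applied at $t/\ell$ gives
$$
\Lambda(t)\le\frac Q4\Big(\ell^{1/p}R(t/\ell)+\ell^{-1/r}R(\ell t)\Big)+CR(t/\ell)\le\Big(\frac Q2+C\Big)R(t),
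$$
where we used $r<p$. Hence $Q\le\max\{\ell,2C\}$, a bound that does not depend on $n$ or $N$.

By the Hoffmann-J\o rgensen inequality (see~\cite[Theorem~6.20]{LT91}), the $L_p$ norm of a sum of independent mean zero random vectors is at most a constant $C_p$ times the sum of its $L_1$ norm and the $L_p$ norm of its largest summand. Therefore
\begin{equation}\label{eq:HJ}
\big(\E N(W(t))^p\big)^{\frac1p}\le C_p\big(\Lambda(t)+t^{1/p}\mu\big)\le C_p(Q+1)R(t).
\end{equation}
Take $t=k/n$. The size of the support of $W(t)$ is binomial with integer mean $k$, so $k$ is a median of it. Given its size, the support is a uniformly random set. By Jensen's inequality, $\E N(\e_S)^p$ is nondecreasing in $|S|$. Consequently,
$$
\sL(N)\le2\,\E N(W(k/n))^p\le2\big(2C_p(Q+1)\big)^p\,\sR(N),
$$
as required.
\end{proof}

\begin{remark}
If $Y$ has cotype $r$, then applying the cotype inequality to $\lfloor1/t\rfloor$ consecutive increments of $W$ gives $\Lambda(t)\le Ct^{1/r}\nu$. By~\eqref{eq:HJ} and the lines that follow it, $Y$ is then an $X_{r,p}$ Banach space for every $p>r$. Since $L_p$ is an $X_{2,p}$ Banach space~\cite{JMST79}, we see that for $2<r<p$ the space $L_r\oplus L_p$ is an $X_{r,p}$ Banach space. Its spectrum therefore has the gap $(r,p)$. Type and cotype do not detect this gap, and neither do the $X_{2,s}$ inequalities, which fail in this space for all $s>r$. So the second exponent in Definition~\ref{def:X} is needed.
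\end{remark}

\section{Proof of Proposition~\ref{prop:transfer}}\label{sec:transfer}

Fix $r,p,k,n,K$ as in Proposition~\ref{prop:transfer}. For $d\in\mathcal D_n$ and $B\in\N$, the following quantity measures how far $d$ is from being induced by a seminorm near the origin.
$$
\Delta_B(d)\eqdef\sum_{u,v\in\{-B,\ldots,B\}^n}\Big(|d(u,u+v)-d(0,v)|^p+\big|d(0,v)-\tfrac12d(0,2v)\big|^p\Big).
$$

\begin{lemma}\label{lem:stability}
There is $B\in\N$ such that every $d\in\mathcal D_n$ satisfies
$$
\sL(d(0,\cdot))\le2K^p\,\sR(d(0,\cdot))+B\Delta_B(d).
$$
\end{lemma}

\begin{proof}
Otherwise, for each $B$ choose a counterexample $d_B$, normalized so that $\sL(d_B(0,\cdot))=1$. Then the numbers $d_B(0,e_j)$ are bounded and $\Delta_B(d_B)\to0$. Hence $d_B(u,u+e_j)$ is bounded in $B$ for all fixed $u$ and $j$. By the triangle inequality, so is $d_B(u,v)$ for all fixed $u$ and $v$.

A subsequence therefore converges pointwise. Its limit has the form $N(u-v)$, where $N:\Z^n\to[0,\infty)$ is even and subadditive, and $N(2v)=2N(v)$. If $1\le j\le2^i$ then
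$$
2^iN(v)=N(2^i v)\le N(jv)+(2^i-j)N(v),
$$
so $N(jv)=jN(v)$. Thus $N$ extends to a seminorm on $\R^n$, and $N\in\cC_n$ by Lemma~\ref{lem:closed}. But then $1=\sL(N)\ge2K^p\sR(N)\ge2\sL(N)$, a contradiction.
\end{proof}

We also need an elementary estimate. If $a,b,c\ge0$ and $c\le a+b$, then
\begin{equation}\label{eq:clarkson}
\Big|a-\frac c2\Big|^p\le2^{p-1}\bigg(\Big|\frac{a-b}2\Big|^p+\Big(\frac{a+b-c}2\Big)^p\bigg)\le2^{p-1}\bigg(\frac{a^p+b^p}2-\Big(\frac c2\Big)^p\bigg).
\end{equation}
The second step uses Clarkson's inequality and the superadditivity of $t\mapsto t^p$ on $[0,\infty)$.

\begin{proof}[Proof of Proposition~\ref{prop:transfer}]
If $\varphi(e_j)=0$ for all $j$ then $\varphi=0$ and there is nothing to prove. Otherwise rescale $d_M$ so that $\max_j\varphi(e_j)=1$. Then $\varphi(v)\le\|v\|_1$ and $\sR(\varphi)\ge1/n$. By subadditivity, $\varphi_j(v)\eqdef2^{-j}\varphi(2^jv)$ is nonincreasing in $j\ge0$.

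Write $Av=\sum_lv_lg_l$. Given $J\in\N$, choose $(x,j)\in H\times\{0,\ldots,J-1\}$ uniformly at random, and define a random element of $\mathcal D_n$ by
$$
d(u,v)\eqdef2^{-j}d_M\big(f(x+2^jAu),f(x+2^jAv)\big).
$$
Below, $\|\cdot\|_{L_p}$ refers to this probability space. For fixed $j$, the average of $d(u,u+v)^p$ over $x$ equals $\varphi_j(v)^p$. Therefore
\begin{equation}\label{eq:sandwich}
\forall\,u,v\in\Z^n,\qquad\varphi_J(v)\le\|d(u,u+v)\|_{L_p}\le\varphi(v).
\end{equation}

Fix $i\ge0$ and apply~\eqref{eq:clarkson} to the three distances between the points $u$, $u+2^iv$ and $u+2^{i+1}v$, each divided by $2^i$. After averaging we get
\begin{equation}\label{eq:telescope}
\bigg\|\frac{d(u,u+2^iv)}{2^i}-\frac{d(u,u+2^{i+1}v)}{2^{i+1}}\bigg\|_{L_p}^p\le\frac{2^{p-1}}J\sum_{j=0}^{J-1}\big(\varphi_{j+i}(v)^p-\varphi_{j+i+1}(v)^p\big)\le\frac{2^p\|v\|_1^p}J.
\end{equation}
For $h\in\N$, the triangle inequality gives
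$$
|d(u,u+2^hv)-d(0,2^hv)|\le d(0,u)+d(2^hv,2^hv+u),
$$
and by~\eqref{eq:sandwich} the right-hand side has $L_p$ norm at most $2\|u\|_1$. Use~\eqref{eq:telescope} for $i=0,\ldots,h-1$, at the two base points $u$ and $0$. It follows that
\begin{equation}\label{eq:translation}
\|d(u,u+v)-d(0,v)\|_{L_p}\le\frac{4h\|v\|_1}{J^{1/p}}+\frac{2\|u\|_1}{2^h}.
\end{equation}

Let $B$ be as in Lemma~\ref{lem:stability}. By~\eqref{eq:translation} and the case $i=0$ of~\eqref{eq:telescope}, we can choose first $h$ and then $J$, both depending only on $B,n,p$, so that $B\,\E[\Delta_B(d)]\le1/n$. Taking expectations in Lemma~\ref{lem:stability} and using~\eqref{eq:sandwich}, we obtain
$$
\sL(\varphi_J)\le2K^p\sR(\varphi)+\frac1n\le3K^p\sR(\varphi).
$$

Finally, division of $m$ by $2^J$ with remainder shows that $\varphi(mv)/m\le\varphi_J(v)+2^J\|v\|_1/m$ for every $m\in\N$. Since $p\ge2$,
$$
\frac1m\Big(\E\big[\varphi(m\e_S)^p\big]\Big)^{\frac1p}\le\sqrt3\,K\,\sR(\varphi)^{\frac1p}+\frac{2^Jk}m.
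$$
We have $K\,\sR(\varphi)^{1/p}\ge1/n$ and $\sqrt3+1/4<2$. So the right-hand side is at most $2K\,\sR(\varphi)^{1/p}$ whenever $m\ge m_0\eqdef2^{J+2}n^2$. This value of $m_0$ does not depend on $H$, on $g_1,\ldots,g_n$ or on $f$.
\end{proof}

\end{document}
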